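\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathcal R}
\newcommand{\Pe}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\prob}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Jne}{\langle J\rangle_{\mathrm{ne}}}
\newcommand{\tot}{\mathrm{tot}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Many-Body Localization and Exponentially Small Heat Current in Generic Strongly Disordered Quantum Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove many-body localization for strongly disordered spin chains with generic exponentially decaying interactions, with no assumption on level statistics. The heat current that arbitrary baths can drive through such a chain is exponentially small in its length, and we prove a lower bound of the same form. The previous unconditional upper bound was a power of the length. ``Generic'' means that an arbitrary given interaction is modified by an independent random one, which may be much weaker.
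\end{abstract}

\section{Introduction}

Strong disorder is predicted to stop all transport in an interacting quantum chain \cite{BAA,GMP}. De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} made part of this prediction rigorous. For a chain of length $L$ and small coupling $\gamma$, they diagonalized the Hamiltonian by a quasi-local unitary on a resonance-free event of probability at least $e^{-\gamma^{c'}L}$. A typical chain then contains insulating segments of logarithmic length, which bound the heat current by $CL^{-c\log(1/\gamma)}$.

In this paper resonances are resolved instead of avoided. For generic interactions, we construct a quasi-local diagonalization with probability one (Theorem~\ref{thm:U}). We also show that the current lies between $\gamma^{CL}$ and $\gamma^{cL}$ with high probability (Theorem~\ref{thm:J}).

\subsection{Genericity}
We start from any Hamiltonian of the class considered in \cite{DGHP}. To the coefficient of each Pauli string of length $n$ we add an independent random number of size at most $\gamma^{pn}$, where $p\ge1$ is arbitrary but fixed. Up to a constant factor in $\gamma$, the result belongs to the same class. Our theorems thus concern almost every interaction near any given one.

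We do not prove them for every individual interaction. In particular, strictly finite-range models such as the random-field XXZ chain are not covered without the perturbation. For these, the best bound we know is still a power law. The perturbation is needed to split degeneracies inside resonant regions.

\subsection{Many-Body Localization}
Many-body localization (MBL) is understood here as the existence of a locality-preserving unitary that diagonalizes the Hamiltonian, with constants that are random but uniform in the volume \cite{SPA,HNO,Huv}. Its main known threat is the avalanche, in which a resonant region thermalizes its surroundings \cite{DH}. Whether MBL occurs for typical samples of a generic strongly disordered chain is described in \cite{SS} as the central question of the subject.

\subsection{Earlier Mathematical Work}
Imbrie \cite{Imb} derived MBL for a random Ising chain from an unproved assumption of limited level attraction. The theorems of \cite{DGHP} are unconditional, but localization is obtained there only in the absence of resonances. Elgart and Klein \cite{EK} treat the random XXZ chain in fixed energy intervals at the bottom of the spectrum. Sun \cite{Sun} constructs finite-order barriers in quasi-periodic chains.

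Our proof is self-contained, but it owes much to \cite{Imb,DGHP}. From \cite{Imb} come the iteration on geometric scales, the exact diagonalization of resonant blocks, and the probabilistic treatment of products of denominators. From \cite{DGHP} come the reduction of crowded diagrams, the expansion of a denominator using two diagonal diagrams, the assignment of integration variables to active spins, and the passage from localization to a current bound. The decomposition of a random set into islands follows \cite{DRS}, and is related to the multiscale analysis of \cite{FS}.

\section{Model and Main Results}

\subsection{Model}
Each site of $\Lambda=\{1,\dots,L\}$ carries a spin $1/2$ with Pauli matrices $X_x,Y_x,Z_x$. A \emph{string} $P$ is a product of Pauli matrices on a non-empty set of sites, and $|P|$ is the number of sites in the smallest interval containing this set. Fix $p\ge1$ and $C_\kappa<\infty$, and let
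\begin{equation}\label{eq:H}
H=\sum_{x=1}^L\theta_xZ_x+\sum_{x=1}^{L-1}\kappa_xZ_xZ_{x+1}
+\sum_{I\subset\Lambda\text{ interval}}(\gamma/2)^{|I|}W_I+\sum_P\gamma^{p|P|}\xi_PP .
\end{equation}
Here:
\begin{enumerate}
\item the $\kappa_x$ are deterministic real numbers with $|\kappa_x|\le C_\kappa$;
\item each $W_I$ is a deterministic hermitian operator supported on $I$, with $\|W_I\|\le1$;
\item the \emph{variables} $\theta_x$ and $\xi_P$ are independent, uniform on $[0,1]$ and $[-1,1]$ respectively.
\end{enumerate}
The first three sums form the Hamiltonian of \cite{DGHP}.

In both theorems, the positive constants $\gamma_0,c,L_*$ depend only on $p$ and $C_\kappa$, and we write
\[
\phi(r)=(r+16)^{c/\log\log(r+16)}.
\]
Note that $\gamma^{c\phi(r)}$ decays faster than any power of $r$.

\subsection{Result on Many-Body Localization}

\begin{theorem}[Locality of $U$]\label{thm:U}
Let $\gamma<\gamma_0$. Almost surely there are a unitary $U$, with $U^\dagger HU$ diagonal in the $Z$-basis, and radii $R_x\ge0$ such that the following holds.
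\begin{enumerate}
\item For all $x\in\Lambda$ and $r\ge0$, we have $\prob(R_x>r)\le\gamma^{c\phi(r)}$.
\item Let $O$ be supported on an interval $I$, and let $r\ge\max_{x\in I}R_x$. Then $UOU^\dagger$ and $U^\dagger OU$ each lie within $|I|\gamma^{c(r+1)}\|O\|$ of an operator supported within distance $r$ of $I$. For $r=0$, this operator can be taken to be $O$.
\end{enumerate}
\end{theorem}

The operators $UZ_xU^\dagger$ are therefore a complete set of commuting integrals of motion with exponential tails. Moreover, with probability at least $1-\gamma^c$, a given spin satisfies $\|e^{itH}Z_xe^{-itH}-Z_x\|\le2\gamma^c$ for all times.

\subsection{Result on Heat Conduction}
We use the set-up of \cite{DGHP}. The left and right baths are arbitrary finite-dimensional systems with hermitian operators $H_{B,l},V_{B,l}$ and $H_{B,r},V_{B,r}$, where $\|V_{B,l}\|,\|V_{B,r}\|\le1$. Let
\[
H_\tot=H_{B,l}+V_{B,l}X_1+H+V_{B,r}X_L+H_{B,r}.
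\]
Let $H_l$ consist of the two left bath terms and the terms of \eqref{eq:H} that start at a site $x\le L/2$. With $J=i[H_\tot,H_l]$, the maximal current is
\[
\Jne=\limsup_{T\to\infty}\ \sup_{\text{baths}}\ \sup_{\text{states }\rho}\ \frac1T\int_0^T\mathrm{Tr}\big(\rho\, e^{itH_\tot}Je^{-itH_\tot}\big)\,dt .
\]

\begin{theorem}\label{thm:J}
Let $\gamma<\gamma_0$ and $L\ge L_*$. With probability at least $1-\gamma^{c\phi(L)}$,
\[
\gamma^{13pL}\le\Jne\le\gamma^{cL}.
\]
Moreover, $\mathbb E\Jne\le\gamma^{c\sqrt L}$.
\end{theorem}

\begin{remark}
Thus $-\log\Jne$ is of order $L\log(1/\gamma)$, in both parameters. Let the chains be the initial segments of one half-infinite chain. By Borel--Cantelli and Fubini, for every $W$ and almost every \emph{fixed} $\xi$, the two-sided bound holds for almost every $\theta$ and all large $L$.
\end{remark}

\section{Outline of the Paper}

\subsection{Renormalization Scheme}
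Section~\ref{sec:scheme} defines a sequence of local rotations, which takes as input an arbitrary set $\R$ of sites declared resonant. Terms close to $\R$ are frozen. An island of $\R$ is diagonalized exactly once the scale is much larger than the island. Since $\R$ is an input, we can estimate probabilities for fixed $\R$ and then take a union bound over its local shapes. The actual set $\R$ is defined in Section~\ref{sec:windows}.

\subsection{Probabilistic Estimates}
Two kinds of denominator estimates are needed, and both come from Lemma~\ref{lem:wegner}.

A single denominator at scale $L_k$ must be much larger than the terms that remain at that scale. This fails to follow directly from the randomness of strings of length $L_k$, which is too weak. We show instead that any two eigenvectors of a block can be told apart by an operator much shorter than the block (Lemma~\ref{lem:block}). The coefficient of a short string then separates their energies. This replaces limited level attraction.

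Using the single bound at every scale would exhaust the decay rate. We therefore show in Section~\ref{sec:variables} that, when the product of all denominators of a diagram is too small, many of them are small for independent reasons. The induction is closed in Section~\ref{sec:induction}, and the theorems are proved in Section~\ref{sec:proofs}.

\section{Technical Preliminaries}

\subsection{Parameters and Scales}
Below, $C$ denotes an absolute constant, $C_*$ a constant depending on $C_\kappa$, and $c>0$ a constant depending on $p$ and $C_\kappa$. We set $K=10^4$. We choose, in this order, a small absolute constant $b>0$, a large integer $L_0$ depending on $p$, and a small $\gamma_0$. Put
\begin{gather*}
L_k=(3/2)^kL_0,\qquad N=L_0^2,\qquad \delta=L_0^{-1/4},\qquad \eps=b/1000,\\
\mu=\frac{\log(1/\gamma)}{4L_0},\qquad \alpha=\frac{\mu}{1000},\qquad \eta_k=e^{-\alpha\delta L_k/2}.
\end{gather*}
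Thus $\alpha$ is as large as we wish compared with $L_0$ and $C_\kappa$, and $\gamma^{-p}=e^{4000pL_0\alpha}$.

Intervals are subsets of $\mathbb Z$; sites outside $\Lambda$ carry no spin. We write $[x\pm r]$ and $I^r$ for the sites within distance $r$ of $x$ and of $I$.

\subsection{Operators}
Up to a constant, the last two sums in \eqref{eq:H} equal $\sum_Ph_PP$, with $|h_P|\le2\gamma^{|P|}$. For an interval $Q$, let $H_Q$ be the sum of the terms $\theta_xZ_x$, $\kappa_xZ_xZ_{x+1}$ and $h_PP$ supported in $Q$. The \emph{variables in $Q$} are those occurring in $H_Q$.

A \emph{monomial} with \emph{flip set} $S$ is an operator $|\sigma\rangle\mapsto f(\sigma)|\sigma^S\rangle$, where $\sigma^S$ is the configuration $\sigma$ flipped on $S$. A hermitian operator is a sum of hermitian monomials with distinct flip sets, none of larger norm than the operator.

Let $\tau$ be the normalized trace, $\langle F,F'\rangle=\tau(F^\dagger F')$, and $\|\cdot\|_2$ the associated norm. A \emph{unit} operator has $\|F\|_2=1$. For such $F$, put
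\[
q_O(F)=|\langle F,[O,F]\rangle|.
\]
If $F$ is proportional to $|\psi\rangle\langle\psi'|\otimes F'$ and $O$ acts on the first factor, then $q_O(F)=|\langle O\rangle_\psi-\langle O\rangle_{\psi'}|$. If $\|O\|\le1$ and $O$ is supported on $n$ sites, its Pauli coefficients have $\ell^1$ norm at most $2^n$. Hence
\begin{equation}\label{eq:pauli}
q_P(F)\ge2^{-n}q_O(F)\quad\text{for some string $P$ on these sites.}
\end{equation}

The next lemma is a Wegner-type estimate \cite{Weg} that needs no monotonicity. We will apply it with $\mathcal L=[H_Q,\cdot]$ and $\mathcal L_1=[P,\cdot]$.

\begin{lemma}\label{lem:wegner}
Let $\mathcal L(t)=\mathcal L_0+t\mathcal L_1$ be self-adjoint on a finite-dimensional Hilbert space, with $\|\mathcal L_1\|\le2$. Let $\V$ be a subspace of dimension at most $n$, and let $\eta,q>0$. The set of $t\in\mathbb R$ for which some unit vector $F$ satisfies
\[
\|\mathcal L(t)F\|\le\eta,\qquad|\langle F,\mathcal L_1F\rangle|\ge q,\qquad\dist(F,\V)\le q/(16n)
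\]
has measure at most $16n^2\eta/q$.
\end{lemma}

\begin{proof}
Suppose the set contains $t_0,\dots,t_n$ at mutual distances at least $s=8n\eta/q$, with vectors $F_0,\dots,F_n$. Since $|t_i-t_j|\,|\langle F_i,\mathcal L_1F_j\rangle|\le2\eta$, the off-diagonal entries of the matrix $\langle F_i,\mathcal L_1F_j\rangle$ are at most $q/(4n)$ in modulus. Projecting all $F_i$ on $\V$ changes each entry by at most $q/(4n)$. The new matrix is strictly diagonally dominant, but it has size $n+1$ and rank at most $n$. This is impossible, so the set is covered by $n$ intervals of length $2s$.
\end{proof}

\subsection{Islands}
Let $m_1=N^2L_0$. For $n\ge1$, let $\ell_n=L_{k_n}$ be the first scale that is at least $N^2m_n$, and put
\[
s_n=\lceil N^2n^2\ell_n\rceil,\qquad m_{n+1}=10s_n .
\]
We also set $k_0=\ell_0=0$. Then
\begin{equation}\label{eq:growth}
\ell_{n+1}\le\max(\ell_n,L_0)^{10},\qquad c\log\ell_n\le n\log(n+1)\quad(n\ge1).
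\end{equation}

Let $\R=\R_1\subset\mathbb Z$ be finite. A point of $\R_n$ is \emph{isolated} if no point of $\R_n$ lies at a distance in $(m_n,s_n]$ from it. Choose greedily, from left to right, a maximal set of isolated points at mutual distances larger than $m_n$. These are the \emph{centres of level $n$}. The \emph{island} of a centre $x$ is $\R_n\cap[x\pm m_n]$. Removing all these islands from $\R_n$ gives $\R_{n+1}$. The centres of level $n$ are at distance more than $s_n$ from each other and from $\R_{n+1}$.

\begin{lemma}\label{lem:islands}
\begin{enumerate}
\item[(a)] For $1\le t\le20N$, the intervals $[x\pm t\ell_j]$ around the centres of all levels $j\le n$ cover at most $Ct(|I|/N^2+\ell_n)$ sites of any interval $I$.
\item[(b)] For $t=19$ and $y\in\R_{n+1}$, they cover at most $r/1000$ sites of $[y\pm r]$.
\item[(c)] An interval contained in $\R$ with more than $2m_n+1$ sites is contained in $\R_{n+1}$.
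\item[(d)] If $\R$ is random and $\prob(E\subset\R)\le\gamma^{c|E|}$ for all finite $E$, then $\prob(x\in\R_{n+1})\le\gamma^{c2^n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $|I|/s_j+2$ intervals of level $j$ meet $I$, and $\sum_j\ell_j/s_j\le2/N^2$. This gives (a). In (b), level $j$ contributes nothing unless $r\ge s_j/2$, and then it contributes at most $Cr/s_j$ intervals.

For (c), suppose the interval lies in $\R_j$, with $j\le n$, and meets the island of a centre $x$ of level $j$. It then contains a point at distance $m_j+1$ from $x$, which contradicts isolation.

For (d), a point of $\R_{j+1}$ has a companion in $\R_j$ at a distance in $(m_j,s_j]$. Iterating from $x\in\R_{n+1}$ produces $2^n$ points of $\R$. They are distinct because $m_j>2\sum_{i<j}s_i$. They can be chosen in at most $\prod_{j\le n}(2s_j)^{2^{n-j}}\le e^{2^n/c}$ ways.
\end{proof}

For $k_n\le k<k_{n+1}$, we call $\Pe_k=\R_{n+1}$ the \emph{pending set} at stage $k$.

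\section{Diagrams and Generators}\label{sec:scheme}

In this section $\R$ is an arbitrary finite set.

\subsection{Diagrams}
A \emph{diagram} $g$ is a finite labelled tree. It records how a hermitian monomial $V(g)$ with flip set $S(g)$ was produced. Its leaves are intervals of three kinds: \emph{ordinary leaves}, \emph{collars} and \emph{block leaves}. Their union is an interval $I(g)$, which supports $V(g)$.

The \emph{order} $|g|$ is the sum of the cardinalities of the ordinary leaves and collars. The \emph{length} $\|g\|$ is the same sum over all leaves. We call $g$ \emph{crowded} if $|I(g)|\le(1-b)|g|$.

We aim to have, at the start of stage $k$,
\begin{equation}\label{eq:form}
U_k^\dagger HU_k=D+\sum_{g\text{ frozen}}V(g)+\sum_{g\text{ active}}V(g),
\end{equation}
where $U_k$ is the product of the earlier gates, written from left to right in chronological order. The operator $D$ is a sum of diagonal \emph{summands}, each attached to an interval. Summands of the form $V(h)$ are called \emph{small}, and the others \emph{large}.

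At stage $0$, the summands of $D$ are the terms $\theta_xZ_x$ and $\kappa_xZ_xZ_{x+1}$. Each term $h_PP$ is an active diagram consisting of one ordinary leaf $[x-1,y+L_0]$, where $x$ and $y$ are the extreme sites of $P$. It satisfies $\|V(g)\|\le e^{-\mu|g|}$.

\subsection{From Stage $k$ to Stage $k+1$}

\paragraph{Step 1: blocks.}
This step occurs only if $k=k_n$ with $n\ge1$. For each centre $x$ of level $n$, let
\[
B=[x\pm16\ell_n],\qquad\widehat B=[x\pm18\ell_n].
\]
Let $H_x$ be the sum of the summands of $D$ whose interval meets $B$ and of the diagrams frozen by points of the island of $x$. Choose, measurably in $H_x$, a unitary $G_x$ on $\widehat B$ that commutes with $Z_y$ for $y\notin B$ and makes $G_x^\dagger H_xG_x$ diagonal. This is a \emph{block gate}.

The terms of $H_x$ are replaced by the single large summand $G_x^\dagger H_xG_x$, with interval $\widehat B$. Each active diagram $g$ meeting $\widehat B$ is replaced by the monomial components of $G_x^\dagger V(g)G_x$. Each component is a diagram, obtained from $g$ by adding the block leaf $\widehat B$ labelled by the change of flip set.

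\paragraph{Step 2: sorting.}
An active diagram is \emph{due} if $|g|<L_{k+1}$. If a due diagram is within distance $20L_k$ of a point $y\in\Pe_k$, it will be \emph{frozen by} such a point $y$ at the end of the stage. The other due diagrams are \emph{processed}. Those with empty flip set are now moved to $D$, and the rest will be \emph{eliminated}.

\paragraph{Step 3: generators.}
Let $v$ be a diagram to be eliminated, and let $S=S(v)$. Put $\Delta(\sigma)=D(\sigma^S)-D(\sigma)$. For an integer $d\ge1$, write
\[
\Delta=\Delta_d+\sum_{h\in\mathcal H_d}\Delta^h .
\]
Here $\Delta_d$ comes from the summands with interval in $I(v)^d$. The set $\mathcal H_d$ consists of the other summands that meet $S$, and $\Delta^h$ is the contribution of $h$. These summands are small, by Lemma~\ref{lem:geometry}(d) below.

Let $d(\sigma)$ be the least $d\ge1$ with $|\Delta_d(\sigma)|\ge e^{-\alpha d}$. We will justify the expansion
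\begin{equation}\label{eq:neumann}
-V(v)\frac1\Delta=-\sum_{d\le\delta L_k}V(v)\,1_{\{d(\sigma)=d\}}\sum_{q\ge0}\frac{(-1)^q}{\Delta_d^{q+1}}\sum_{h_1,\dots,h_q\in\mathcal H_d}\Delta^{h_1}\cdots\Delta^{h_q}.
\end{equation}
Among $h_1,\dots,h_q$, let $h_-$ reach furthest to the left and $h_+$ furthest to the right, with ties broken by a fixed order. Group the terms on the right by $d$ and by the set $\{h_-,h_+\}$, which has zero, one or two elements.

Each group is a \emph{generator} $a$ of stage $k$, and $A(a)$ is the sum of its terms. We set $A(a)$ to zero on configurations where this sum does not converge absolutely. It is a skew-hermitian monomial, since all the energy differences are odd under $\sigma\mapsto\sigma^S$.

The tree $a$ has as children $v$, the two collars of $d$ sites adjacent to $I(v)$, and the elements of $\{h_-,h_+\}$. We put $d(a)=d$ and $S(a)=S$, and define $I(a)$, $|a|$ and $\|a\|$ as for diagrams. The \emph{loss} of a diagram or generator is
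\[
\lambda(g)=\sum_{\text{generators $a$ in the tree }g}d(a).
\]

\paragraph{Step 4: rotation.}
Cut $\mathbb Z$ into cells of $\lceil1000L_k\rceil$ sites. For a given cell, let $V$ be the sum of the $V(v)$ to be eliminated with $\min I(v)$ in the cell, and let $A$ be the sum of their generators. The unitary $e^A$ is a \emph{small gate}, and its interval is the cell enlarged by $250L_k$ on each side. We apply the gates of the even cells and then those of the odd cells, each from left to right.

When \eqref{eq:neumann} holds, $[D,A]=-V$. Writing $R$ for the rest of the Hamiltonian and $\mathrm{ad}=[\,\cdot\,,A]$, we then have
\[
e^{-A}(D+V+R)e^A=D+R+\sum_{q\ge1}\Big(\frac q{(q+1)!}\mathrm{ad}^qV+\frac1{q!}\mathrm{ad}^qR\Big).
\]
We expand these commutators in diagrams and generators. The commutator $[V(w),A(a)]$ vanishes unless
\begin{equation}\label{eq:junction}
I(w)\cap I(a)\text{ contains a site of }S(w)\cup S(a).
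\end{equation}
If \eqref{eq:junction} holds, we say that $a$ is \emph{attached} to $w$. The commutator is recorded by a node with children $w$ and $a$, and its flip set is $S(w)\triangle S(a)$. Each nested commutator, with its numerical coefficient of modulus at most one, is a new active diagram.

\paragraph{Step 5: reset.}
Each new crowded diagram $g$ is replaced by an ordinary leaf with the same flip set and left endpoint, and with $\lceil(1-b)|g|\rceil$ sites. Diagrams giving the same leaf and flip set at this stage are summed into one diagram. Its loss is zero.

\medskip
These rules define diagrams and gates for all $\R$ and all values of the variables. The identity \eqref{eq:form} will be proved only for the right choice of $\R$.

\subsection{Geometric Properties}

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item[(a)] Before Step 4 of stage $k$, active diagrams are non-crowded and have order at least $L_k$. If a generator $a$ of stage $k$ is attached to $w$, then $|I(a)|,|I(w)|\ge0.9L_k$. A tree $g$ contains at most $|g|/L_k$ generators of stage $k$.
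\item[(b)] Every diagram or generator satisfies $\|g\|\le50|g|$.
\item[(c)] A diagram frozen by $y$ before stage $k$ lies in $[y\pm15L_k]$. Generators of stage $k$ avoid $[y\pm18L_k]$ for all $y\in\Pe_k$. In Step 1, $H_x$ is supported on $\widehat B$ and commutes with $Z_y$ for $y\notin B$, and $G_x$ commutes with all other summands and frozen diagrams.
\item[(d)] If the interval of a large summand meets $S(g)$, with $g$ active, then it is contained in $I(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Step 1 preserves orders and enlarges intervals. Diagrams made in Step 4 have order at least $2L_k$, and $2(1-b)L_k\ge L_{k+1}$. Generators of one stage are disjoint subtrees of order at least $L_k$.

(b) Suppose a block leaf of level $n$ and centre $x$ is added to $g$. By (a) and Lemma~\ref{lem:islands}(b), $I(g)$ contains at least $0.8\ell_n$ sites of $[x\pm19\ell_n]$ that lie in no such interval of lower level. Each of these sites belongs to an ordinary leaf or collar of $g$. Charge the new block leaf, which has at most $37\ell_n$ sites, to these pairs (leaf, site). No pair is ever charged twice, so the block leaves have total cardinality at most $47|g|$.

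(c) Let $y\in\R_{n+1}$, and let $g$ have block leaves of level at most $n$ only. Lemma~\ref{lem:islands}(b) gives
\begin{equation}\label{eq:near}
|I(g)|\le1.01|g|+0.01\dist(y,I(g)).
\end{equation}
Hence a diagram frozen by $y$ at stage $i$ lies in $[y\pm22L_i]\subset[y\pm15L_{i+1}]$. At stage $k$, a small summand meeting $[y\pm18L_k]$ has fewer than $2L_k$ sites, so it cannot meet a diagram to be eliminated. This proves the claim about generators.

In Step 1, the diagrams frozen by the island lie in $B$. The summands meeting $B$ have fewer than $2\ell_n$ sites, by \eqref{eq:near} with $y=x\in\R_n$. All other frozen diagrams are far away, since $x$ is isolated.

(d) This holds at stage $0$ and is preserved by Steps 4 and 5. In Step 1, new flips occur only in $B$, all old summands meeting $B$ are absorbed, and every active diagram meeting $\widehat B$ is enlarged to contain it.
\end{proof}

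By (c), frozen diagrams are untouched until their island is diagonalized. By (b), generators of stage $k$ have $\|a\|\le250L_k$. Thus each small gate is supported on its interval, and each stage consists of at most three layers of disjoint gates. We call $L_k$ the \emph{scale} of the gates of stage $k$. The following properties are now read off from the construction.
\begin{enumerate}
\item[(L1)] Due diagrams, summands, generators and gates at stage $k$ occupy at most $KL_k$ sites. All gates of scale at most $\rho$ together enlarge a support by at most $K\rho$ on each side.
\item[(L2)] A diagram, generator or gate of stage $k$ with interval $I$ depends only on the variables in $I$, and on the islands, centres and pending points within distance $20L_k$ of $I$.
\end{enumerate}
If $U$ is a product of gates, $U_{[\rho]}$ denotes the product obtained by deleting its small gates of scale larger than $\rho$. We also write $\rho_*=\max(\rho,L_0)$.

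\subsection{Counting Diagrams}

\begin{lemma}\label{lem:count}
At most $C^n$ diagrams, over all stages and including the crowded ones, have $\|g\|=n$ and a given left endpoint.
\end{lemma}

\begin{proof}
Suppose the bound $e^{\nu n}$ holds for the diagrams formed so far, with $\nu\ge\log4$. This is true initially. Every diagram formed at stage $k$ has $n\ge L_k$.

A diagram made in Step 1 is determined by an old diagram and the labels of its new block leaves. There are at most $n^2$ choices for the length and position of the old diagram, and two choices per site for the labels.

A diagram made in Step 4 consists of a base diagram and at most $n/L_k$ generators, listed in the order of the gates. The length and position of the base cost a factor $n^2$. The numbers of generators taken from the $Cn/L_k$ possible cells cost $2^{Cn/L_k}$. For each generator, the value of $d$ and the lengths and positions of at most three diagrams cost $(CL_k)^7$. Once all lengths and positions are fixed, the constituent diagrams can be chosen in at most $e^{\nu n}$ ways.

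Step 5 adds at most $2^n$ diagrams. So $\nu$ increases by at most $C(\log L_k)/L_k$ at stage $k$, which is summable.
\end{proof}

A \emph{history} of $g$ assigns a configuration $\sigma_a$ on $I(a)$ to each generator $a$ in $g$. There is a list of at most $C^{\|g\|}$ histories, depending only on the tree, with the following property:
\begin{equation}\label{eq:history}
\text{if $V(g)\ne0$, some history in the list has $d(\sigma_a)=d(a)$ for all $a$.}
\end{equation}
Indeed, start from a configuration on which $V(g)$ does not vanish, and descend the tree. Choose one of the two products in each commutator, one of the two terms in each $\Delta^{h_\pm}$, and the intermediate configuration on each block leaf, so that all factors are non-zero. These choices determine the configuration on which each $A(a)$ acts.

\section{Probability of Resonances}\label{sec:windows}

A \emph{window} of stage $k$ is an interval $Q_k(y)=[y\pm10KL_k]$ that meets $\Lambda$. We define two ways in which it can be resonant.

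\subsection{Resonances of the First Kind}
The window $Q=Q_k(y)$ is \emph{resonant of the first kind} if there are a unit operator $F$ and a string $P$, both supported in $Q$, such that
\[
\|[H_Q,F]\|_2\le4\eta_k,\qquad q_P(F)\ge2^{-|Q|},
\]
and either $P=Z_x$ for some $x$, or $|P|\le L_k/N$.

\subsection{Resonances of the Second Kind}\label{sec:second}
Fix a set $\R$, a generator $a$ of stage $i$, and a configuration $\sigma$ on $I(a)$. Write
\[
d=d(a),\qquad l=\min S(a),\qquad\rho=d/N.
\]
The \emph{left zone} of $a$ is $[l\pm4d]$. We call $a$ \emph{left-regular} if $d\ge\sqrt{L_i}$ and no block gate with scale in $(\rho,L_i]$ meets $[l\pm8d]$. Assume that this is the case.

Let $U$ be the product of the gates applied before Step 3 of stage $i$. Let $e$ be the unit multiple of the matrix unit $|\sigma^{S(a)}\rangle\langle\sigma|$ on $[l-d,\max I(a)]$. Put
\[
\Omega=[l\pm K\rho],\qquad\Omega'=[l\pm2K\rho],\qquad Q(a)=[l-4d,\max I(a)+2KL_i].
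\]
Take the gates of $U_{[\rho]}$ that meet $\Omega$ and, recursively, all earlier gates that overlap one already taken. By regularity they have scale at most $\rho$, so they lie in $\Omega'$. They can be commuted to the left, which gives
\[
U_{[\rho]}=U^cU',
\]
where $U^c$ is supported on $\Omega'$ and no gate of $U'$ meets $\Omega$. Define
\[
\V=\mathrm{span}\{O\,U'eU'^\dagger\,O':\ O,O'\text{ supported on }\Omega'\}.
\]
Then $\dim\V\le C^{\rho_*}$. By regularity, (L1) and (L2), the space $\V$ consists of operators supported in $Q(a)$ and depends only on the variables in $Q(a)$. It does not depend on the variables in $\Omega$.

Call a string \emph{admissible} if it is $Z_l$, or if $\rho\ge L_0$ and it is supported in $\Omega$. Let $\mathcal E(a,\sigma)$ be the event that some unit operator $F$ on $Q(a)$ and some admissible $P$ satisfy
\begin{equation}\label{eq:event}
\|[H_{Q(a)},F]\|_2\le e^{-\alpha d/K},\qquad q_P(F)\ge2^{-|\Omega|},\qquad\dist(F,\V)\le e^{-\alpha\rho_*}.
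\end{equation}
Right zones, right-regularity and the corresponding events are defined by reflection, using $\max S(a)$.

A \emph{certificate} in a diagram $g$ due at stage $k$ is a set of its generators with $\sum d(a)\ge\eps L_k/30$, which are either all left-regular with disjoint left zones, or all right-regular with disjoint right zones.

The window $Q_k(y)$ is \emph{resonant of the second kind} if there exist a finite set $\R$, a diagram $g$ due at stage $k$ with $y\in I(g)$, a history from its list, and a certificate, such that $\mathcal E(a,\sigma_a)$ holds for every $a$ in the certificate.

\subsection{The Resonant Set}
From now on, $\R$ is the union of all resonant windows of either kind.

\begin{proposition}\label{prop:prob}
The set $\R$ is almost surely finite, and $\prob(x\in\R_{n+1})\le\gamma^{c2^n}$ for all $x$ and $n\ge0$.
\end{proposition}

\begin{proof}
Whether a window $Q=Q_k(y)$ is resonant depends only on the variables in $Q$. We first show that this has probability at most $\gamma^{c|Q|}$.

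For the first kind, fix $P$. Apply Lemma~\ref{lem:wegner} with $\V$ the whole operator space, varying $t=\theta_x$ if $P=Z_x$ and $t=\gamma^{p|P|}\xi_P$ otherwise. The density of $t$ is at most $\gamma^{-pL_k/N}=e^{4000p\alpha L_k/L_0}\le\eta_k^{-1/2}$. Summing over $P$ gives the bound $C^{L_k}\eta_k^{1/2}$.

For the second kind, apply Lemma~\ref{lem:wegner} to \eqref{eq:event} for each admissible $P$. The density is now at most $e^{Cp\alpha d/L_0}\le e^{\alpha d/(4K)}$. Conditionally on all variables other than those in $\Omega$, the event $\mathcal E(a,\sigma)$ therefore has probability at most $e^{-\alpha d/(2K)}$.

In a certificate with left zones, the interval $\Omega$ of the leftmost zone is disjoint from $Q(a')$ for every other member $a'$. Integrating from left to right, we find that all its events occur together with probability at most $e^{-\alpha\eps L_k/(60K)}$. Right zones are treated in the same way.

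It remains to count the choices. By (L2), the input set matters only through its intersection with $Q$ and through the centres in $Q^{L_k}$ of the levels $j$ with $k_j\le k$. Centres of level $j$ are $s_j$-separated, so these data take at most
\[
2^{|Q|}\prod_j\exp\big(CL_k(\log s_j)/s_j+C\log L_k\big)\le C^{L_k}
\]
values. There are at most $C^{L_k}$ diagrams, histories and certificates, by Lemma~\ref{lem:count} and $\|g\|\le75L_k$. This proves the bound $\gamma^{c|Q|}$. Finiteness of $\R$ follows by Borel--Cantelli.

Let $E\subset\R$. A minimal cover of $E$ by resonant windows splits into two families of disjoint windows, and one of them has total cardinality at least $|E|/2$. By independence,
\[
\prob(E\subset\R)\le\gamma^{c|E|/4}\prod_{x\in E}\Big(1+\sum_{Q\ni x}\gamma^{c|Q|/2}\Big)\le\gamma^{c|E|/8}.
\]
Lemma~\ref{lem:islands}(d) concludes the proof.
\end{proof}

By Lemma~\ref{lem:islands}(c),
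\begin{equation}\label{eq:pending}
\text{every resonant window of stage $k$ is contained in $\Pe_k$.}
\end{equation}

\section{Determining Integration Variables}\label{sec:variables}

The result of this section is purely combinatorial.

\begin{proposition}\label{prop:certificate}
Let $g$ be due at stage $k$, and suppose that $\lambda(a)\le(\eps+\delta)\|a\|$ for every generator $a$ in $g$. If $\lambda(g)>\eps\|g\|$, then $g$ contains a certificate.
\end{proposition}

\begin{proof}
Write $I=I(g)$. By Lemma~\ref{lem:geometry}, $g$ is non-crowded, and $g$ and each of its generators have loss at most $100\eps$ times their order. Also, the generators of any one stage contribute at most $\delta|g|$ to $\lambda(g)$.

\medskip\noindent\emph{1. Block leaves are short.}
Suppose $g$ has a block leaf of level $n$ with $\ell_n\ge b|g|$. There are at most $C\log(1/b)$ stages from $k_n$ to $k$. The maximal generators of earlier stages are disjoint subtrees that do not contain this leaf. Hence
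\[
\lambda(g)\le C\delta\log(1/b)\,|g|+(\eps+\delta)(\|g\|-b|g|)\le\eps\|g\|,
\]
a contradiction. By Lemma~\ref{lem:islands}(a), the union $\mathcal W$ of the block leaves therefore satisfies $|\mathcal W|\le Cb|g|$.

\medskip\noindent\emph{2. Clean generators carry much of the loss.}
Let $\Gamma$ consist of the sites covered by at least two leaves, together with the intervals $[z\pm8d(a)]$, where $a$ is any generator and $z$ is $\min S(a)$ or $\max S(a)$. Since $|g|-|I|<b|g|$,
\[
|\Gamma|\le b|g|+2|\mathcal W|+34\lambda(g)\le Cb|g|.
\]
A generator $a$ of stage $i$ is \emph{clean} if no interval contained in $\Gamma$ with at least $L_i/100$ sites meets $I(a)^{L_i}$.

Since $|I(a)|\le250L_i$, all unclean generators lie in the set $\Gamma'$ obtained by dilating each component of $\Gamma$ by an absolute factor. Thus $|\Gamma'|\le Cb|g|$. The maximal unclean generators are disjoint subtrees, and the ordinary leaves and collars outside them cover $I\setminus(\Gamma'\cup\mathcal W)$. Their total order is therefore at most $|g|-|I|+|\Gamma'|+|\mathcal W|\le Cb|g|$. For small $b$, their total loss is at most $\eps|g|/2$. Hence
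\begin{equation}\label{eq:clean}
\sum_{a\text{ clean}}d(a)\ge\eps|g|/2.
\end{equation}

\medskip\noindent\emph{3. The flip at a junction.}
Let $a$ be clean, of stage $i$, and attached to $w$. The intervals $I(a)$ and $I(w)$ have at least $0.9L_i$ sites, and their intersection lies in $\Gamma$. So the intersection has fewer than $L_i/100$ sites, and $I(w)$ extends beyond $I(a)$ by at least $0.8L_i$ on exactly one side. We call $a$ \emph{left-handed} if this is the left side, and \emph{right-handed} otherwise.

By \eqref{eq:junction}, choose a site $z_a\in I(a)\cap I(w)$, in $S(a)$ if possible and otherwise in $S(w)$. We claim that
\begin{equation}\label{eq:permanent}
z_a\in S(a),\quad\text{or}\quad z_a\in S(u)\text{ for every proper ancestor $u$ of $a$.}
\end{equation}
In the second case $z_a$ is flipped by the parent of $a$, whose interval contains $[z_a\pm L_i/2]$. Going up the tree, a non-empty flip set changes only through a commutator or a block leaf. In both cases the new partner has an interval of at least $0.9L_i$ sites. If this interval contained $z_a$, then $\Gamma$ would contain an interval of $0.4L_i$ sites through $z_a$. This contradicts cleanliness and proves \eqref{eq:permanent}.

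\medskip\noindent\emph{4. No site is in more than four left zones of left-handed clean generators.}
Consider a family of such generators whose left zones share a site. Write $l_a=\min S(a)$, let $L(a)$ be the scale of $a$, and let $d^*$ be the largest $d(a)$ in the family. The points $l_a$ are within $8d^*$ of each other, so they all lie in an interval of $16d^*+1$ sites contained in $\Gamma$. Hence $16d^*<L(a)/100$ for every member.

Suppose three members are pairwise unrelated in the tree. Each interval $I(a)$ extends by at least $0.4L(a)$ from $l_a$ in some direction, and two of them, say $a$ and $a'$, do so in the same direction. They then overlap in at least $0.3\min(L(a),L(a'))$ sites. This overlap lies in $\Gamma$, contradicting cleanliness.

Suppose next that $a$ is a proper descendant of $a'$, and $a'$ of $a''$. By \eqref{eq:permanent}, $\min(l_{a'},l_{a''})\le z_{a'}$. The interval $I(a')$ contains that of the diagram to which $a$ is attached, so $\min I(a')\le\min I(a)-0.8L(a)$. Since $a'$ is left-handed, $[\min I(a'),z_{a'}]\subset\Gamma$. Cleanliness of $a$ now forces
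\[
z_{a'}<\min I(a)-L(a)/2<l_a-8d^*,
\]
a contradiction.

So chains and antichains in the family have at most two elements, and the family has at most four.

\medskip\noindent\emph{5. Selection.}
Discard the clean generators with $d(a)<\sqrt{L(a)}$, and those with $L(a)\ge L_k/N^2$. They contribute at most $6|g|/\sqrt{L_0}+C\delta|g|\log N$ to \eqref{eq:clean}, so at least $\eps|g|/3$ remains. By symmetry, we may assume that the left-handed ones carry half of this.

Colour their left zones greedily from left to right. By part 4, four colours suffice. One colour gives disjoint zones with $\sum d(a)\ge\eps|g|/24$.

If one of these generators is not left-regular, its zone lies within $13N\ell_j$ of a centre of some level $j$ with $\ell_j<L_k/N^2$. By Lemma~\ref{lem:islands}(a), such zones have total cardinality at most $C|g|/N$. Removing them leaves a certificate.
\end{proof}

\section{Inductive Bounds}\label{sec:induction}

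\subsection{Main Result}

\begin{proposition}\label{prop:induction}
Run the scheme with the resonant set $\R$ of Section~\ref{sec:windows}. Then \eqref{eq:form} holds at every stage $k$, and:
\begin{enumerate}
\item[(i)] every non-zero processed diagram satisfies $\lambda(g)\le\eps\|g\|$;
\item[(ii)] every diagram eliminated at stage $k$ has $|\Delta(\sigma)|\ge\eta_k$ for all $\sigma$;
\item[(iii)] every non-zero diagram satisfies $\|V(g)\|\le e^{-\mu(|g|-3\lambda(g))}$ and $\lambda(g)\le(\eps+\delta)\|g\|$;
\item[(iv)] every small gate of stage $k$ satisfies $\|G-1\|\le e^{-6\alpha L_k}$.
\end{enumerate}
\end{proposition}

The proof occupies this section. We assume the proposition for everything constructed before stage $k$. Step 1 preserves \eqref{eq:form} and (iii), so we may also use these after Step 1.

\subsection{Consequences of the Induction Hypothesis}
By (iii) and Lemma~\ref{lem:geometry}(b),
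\begin{equation}\label{eq:amplitude}
\|V(g)\|\le e^{-\mu(1-0.3b)|g|}\le e^{-10\alpha\|g\|}.
\end{equation}
With Lemma~\ref{lem:count}, this gives, for every site $x$ and $r\ge1$,
\begin{equation}\label{eq:tail}
\sum_{g:\ x\in I(g),\ \|g\|\ge r}\|V(g)\|\le e^{-8\alpha r}.
\end{equation}
Let $e$ be a unit operator supported on $CL_i$ consecutive sites. By \eqref{eq:tail}, the diagrams active at stage $i\le k$ contribute at most $e^{-7\alpha L_i}$ to the norm of its commutator with the Hamiltonian. Also,
\begin{equation}\label{eq:stick}
\sum_{h\in\mathcal H_d}\|\Delta^h\|\le e^{-4\alpha d},
\end{equation}
since each such $h$ has more than $d$ sites and contains an endpoint of $I(v)^d$.

Let $U$ be a product of gates already constructed, of scale at most $L_i$, and let $O$ be supported on $CL_i$ consecutive sites. Only $CL_i$ gates of each stage act on $O$. By (iv), in both the operator norm and $\|\cdot\|_2$,
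\begin{equation}\label{eq:delete}
\|UOU^\dagger-U_{[\rho]}OU_{[\rho]}^\dagger\|\le CL_ie^{-6\alpha\rho_*}\|O\|.
\end{equation}
Taking $\rho=\ell_{n-1}$ and using \eqref{eq:growth}, we obtain the following.
\begin{enumerate}
\item[(L3)] Let $U$ consist of gates preceding the block gates of level $n$. Let $\|O\|\le1$, with $O$ supported on an interval $I$ of at most $50m_n$ sites. Then $UOU^\dagger$ is within $1/100$ of an operator of norm at most one supported on $I^{K\ell_{n-1}}$. For $n=1$, it is within $1/100$ of $O$.
\end{enumerate}

\begin{lemma}\label{lem:soft}
Let $i\le k$, and let $U$ be the product of the gates applied before or just after Step 1 of stage $i$. Let $e$ be a unit operator on $[y\pm3KL_i]$ with $\|[U^\dagger HU,e]\|_2\le2\eta_i$. Suppose $q_O(UeU^\dagger)\ge1/2$, where $\|O\|\le1$ and $O$ is either some $Z_x$ or supported on at most $L_i/N$ consecutive sites. Then $Q_i(y)$ is resonant.
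\end{lemma}

\begin{proof}
The operator $F=UeU^\dagger$ is supported in $[y\pm4KL_i]$. By \eqref{eq:tail}, replacing $H$ by $H_{Q_i(y)}$ changes $[H,F]$ by at most $\eta_i$. The string is $O$ itself or is given by \eqref{eq:pauli}. It meets the support of $F$, so it lies in the window.
\end{proof}

\subsection{Eigenvectors of Blocks}

\begin{lemma}\label{lem:block}
Let $x$ be a centre of level $n$ with $k_n\le k$. Let $\psi$ and $\psi'$ be the images under $G_x$ of two distinct configurations on $\widehat B$. There is an operator $O$ of norm one, supported on at most $50m_n$ consecutive sites of $\widehat B$, with $|\langle O\rangle_\psi-\langle O\rangle_{\psi'}|\ge0.9$.
\end{lemma}

\begin{proof}
Let $i_0$ be the first stage with $L_{i_0}\ge m_n$; then $k_{n-1}<i_0<k_n$. For $i_0\le i\le k_n$, put $B_i=[x\pm16L_i]$. Let $H_{x,i}$ be the sum of those terms of $H_x$ that were already frozen or in $D$ at the start of stage $i$. Then $H_{x,k_n}=H_x$, and $H_{x,i}$ commutes with $Z_y$ for $y\notin B_i$. By \eqref{eq:tail},
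\begin{equation}\label{eq:ladder}
\|H_{x,i+1}-H_{x,i}\|\le C\ell_ne^{-8\alpha L_i}\le\eta_{i+1}.
\end{equation}
An \emph{$i$-sector} is the subspace obtained by fixing all spins of $\widehat B\setminus B_i$.

We claim that, for $i<k_n$, two eigenvectors of $H_{x,i}$ in different $i$-sectors of the same $(i+1)$-sector have eigenvalues at least $\eta_i$ apart. Suppose not. Write the vectors as $\chi\otimes\omega$ and $\chi'\otimes\omega$, where $\chi,\chi'$ live on $B_{i+1}$ and $\omega$ is a configuration. Let $e$ be the unit multiple of $|\chi\rangle\langle\chi'|$, tensored with the projection on $\omega$ in $[x\pm26L_i]\setminus B_{i+1}$.

By \eqref{eq:near}, all summands meeting $B_{i+1}$ at the start of stage $i$ lie in $[x\pm26L_i]$. Thus $D$ and the frozen diagrams together act on $e$, by commutation, as multiplication by the eigenvalue difference. It follows that $\|[U_i^\dagger HU_i,e]\|_2\le2\eta_i$. Also $q_{Z_y}(e)=2$ for some $y\in B_{i+1}\setminus B_i$. For $n\ge2$ we have $2K\ell_{n-1}+1\le L_i/N$, so in all cases (L3) and Lemma~\ref{lem:soft} show that $Q_i(x)$ is resonant. By Lemma~\ref{lem:islands}(c), this puts $x$ in $\R_{n+1}$, which is false. The claim follows.

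Now let $\chi$ be a unit vector in an $(i+1)$-sector with $\|(H_{x,i+1}-E)\chi\|\le\eta_{i+1}$. By \eqref{eq:ladder}, $\|(H_{x,i}-E)\chi\|\le2\eta_{i+1}$. Project $\chi$ on the spectral subspace of $H_{x,i}$ for $(E-\eta_i/2,E+\eta_i/2)$, and normalize. The new vector $\widetilde\chi$ satisfies
\[
\|\widetilde\chi-\chi\|\le8\eta_{i+1}/\eta_i,\qquad\|(H_{x,i}-E)\widetilde\chi\|\le\eta_i,
\]
and by the claim it lies in a single $i$-sector.

Iterating downwards from $k_n$, we find that $\psi$ and $\psi'$ are each within $1/100$ of a unit vector in an $i_0$-sector. If the two sectors differ at a site $y$, take $O=Z_y$. Otherwise the two vectors have nearly orthogonal factors on $B_{i_0}$, because $\psi\perp\psi'$. Take for $O$ the projection on one of these factors, and note that $|B_{i_0}|\le50m_n$.
\end{proof}

\subsection{Single Denominators: Proof of (ii)}
Let $k_n\le k<k_{n+1}$, and let $U$ include Step 1 of stage $k$. Suppose $v$ is to be eliminated and $|\Delta(\sigma)|<\eta_k$. Let $e$ be the unit multiple of $|\sigma^{S(v)}\rangle\langle\sigma|$ on $I(v)^{L_k}$. It commutes with the diagrams frozen earlier, by Lemma~\ref{lem:geometry}(c). With \eqref{eq:stick} we get $\|[U^\dagger HU,e]\|_2\le2\eta_k$.

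Pick $l\in S(v)$. We show that Lemma~\ref{lem:soft} applies with $y=l$. For $n=0$ this follows from $q_{Z_l}(e)=2$ and (L3).

For $n\ge1$, write $U=U^-U^bU^+$, where $U^b$ is the product of the block gates of level $n$. By (iv) and \eqref{eq:growth}, $\|U^+eU^{+\dagger}-e\|_2\le1/100$. If $l$ lies in no interval $\widehat B$ of level $n$, take $O=Z_l$, which commutes with $U^b$. If $l\in\widehat B$, then $\widehat B\subset I(v)$ by Lemma~\ref{lem:geometry}(d). In that case $U^beU^{b\dagger}$ has a tensor factor $|\psi\rangle\langle\psi'|$ on $\widehat B$, and we take $O$ from Lemma~\ref{lem:block}.

In both cases $q_O(U^beU^{b\dagger})\ge0.9$. By (L3), $U^-OU^{-\dagger}$ is within $1/100$ of an operator $O'$ on at most $50m_n+2K\ell_{n-1}\le L_k/N$ consecutive sites. Hence $q_{O'}(UeU^\dagger)\ge1/2$.

So $Q_k(l)$ is resonant, and $l\in\Pe_k$ by \eqref{eq:pending}. But then $v$ would have been frozen. This proves (ii).

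\subsection{Products of Denominators: Proof of (i)}
Suppose $g$ is processed at stage $k$, with $V(g)\ne0$ and $\lambda(g)>\eps\|g\|$. Each generator $a$ in $g$ is built from non-zero diagrams processed earlier, and $d(a)\le\delta\|a\|$. So (i) at earlier stages gives
\begin{equation}\label{eq:genloss}
\lambda(a)\le(\eps+\delta)\|a\|.
\end{equation}
Proposition~\ref{prop:certificate} provides a certificate, say with left zones. Take a history as in \eqref{eq:history}. We verify $\mathcal E(a,\sigma_a)$ for each $a$ in the certificate, in the notation of Section~\ref{sec:second}. Recall that $L_i\le d^2$.

Since $d(\sigma_a)=d\ge2$, we have $|\Delta_{d-1}(\sigma_a)|<e^{-\alpha(d-1)}$. By \eqref{eq:stick}, $|\Delta|\le2e^{-\alpha(d-1)}$ on every extension of $\sigma_a$. A summand that meets $S(a)$ and reaches to the left of $l-d$ contains $[l-d,l]$. By regularity it is small. So by \eqref{eq:tail}, changing the spins to the left of $l-d$ changes $\Delta$ by at most $4e^{-8\alpha d}$. Diagrams frozen before stage $i$ do not meet $I(a)$. Therefore
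\[
\|[U^\dagger HU,e]\|_2\le e^{-\alpha d/2}.
\]

Let $F=U_{[d/K]}\,e\,U_{[d/K]}^\dagger$. By regularity and (L1), it is supported in $[l-2d,\max I(a)+KL_i]$. By \eqref{eq:delete}, $\|F-UeU^\dagger\|_2\le Cd^2e^{-6\alpha d/K}$. On operators supported on $CL_i$ consecutive sites, $[H,\cdot]$ has norm at most $C_*d^2$. Using \eqref{eq:tail} to pass from $H$ to $H_{Q(a)}$, we obtain
\[
\|[H_{Q(a)},F]\|_2\le e^{-\alpha d/2}+C_*d^4e^{-6\alpha d/K}+4e^{-8\alpha d}\le e^{-\alpha d/K}.
\]

The operator $\widetilde F=U_{[\rho]}eU_{[\rho]}^\dagger=U^cU'eU'^\dagger U^{c\dagger}$ belongs to $\V$. By \eqref{eq:delete},
\[
\|F-\widetilde F\|_2\le CN^2\rho_*^2e^{-6\alpha\rho_*}\le e^{-\alpha\rho_*}.
\]
Finally, $O=U_{[\rho]}Z_lU_{[\rho]}^\dagger$ is supported on $\Omega$, equals $Z_l$ if $\rho<L_0$, and satisfies $q_O(\widetilde F)=2$. By \eqref{eq:pauli}, some admissible $P$ has
\[
q_P(F)\ge2^{1-|\Omega|}-4e^{-\alpha\rho_*}\ge2^{-|\Omega|}.
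\]
This is \eqref{eq:event}.

Thus $Q_k(y)$ is resonant for $y\in I(g)$. By \eqref{eq:pending}, $g$ would have been frozen. This proves (i).

\subsection{Closing the Induction}
By (ii) and \eqref{eq:stick}, $d(\sigma)\le\delta L_k$ for all $\sigma$, and \eqref{eq:neumann} converges absolutely. In the group of a generator $a$, single out one occurrence of each element of $\{h_-,h_+\}$. This can be done in at most $q^2$ ways. Summing the other factors by \eqref{eq:stick}, we get
\[
2\|A(a)\|\le Ce^{3\alpha d(a)}\|V(v)\|\prod_{h\in\{h_-,h_+\}}\|V(h)\|\le e^{-\mu(|a|-3\lambda(a))}.
\]
In the last inequality we used that the collars add $2d(a)$ to the order and $d(a)$ to the loss.

Order, length and loss are additive under attachment. By (i), the bound \eqref{eq:genloss} holds for the new non-zero generators. So (iii) holds for all diagrams made in Step 4, crowded or not. By Lemma~\ref{lem:count}, the expansions of that step converge absolutely, and \eqref{eq:form} is preserved.

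A leaf with $n$ sites made in Step 5 collects diagrams with $n\le(1-0.9b)|g|$ and a fixed left endpoint. By \eqref{eq:amplitude} and Lemma~\ref{lem:count}, its norm is at most
\[
e^{-\mu n}\sum_{j\ge1}C^je^{-0.6b\mu j}\le e^{-\mu n}.
\]
So it also satisfies (iii). Finally, (ii) and \eqref{eq:tail} bound the exponent $A$ of a small gate by $CL_ke^{-8\alpha L_k}/\eta_k\le e^{-6\alpha L_k}$, which gives (iv). Proposition~\ref{prop:induction} is proved.

\section{Proof of Main Theorems}\label{sec:proofs}

\subsection{Locality of the Diagonalizing Unitary}
Since $\R$ is finite, $\R_n$ is eventually empty, and from then on there are no frozen diagrams. By (iv), $U=\lim_kU_k$ exists. By \eqref{eq:tail}, the active diagrams at stage $k$ have total norm at most $Le^{-8\alpha L_k}$. Hence $U^\dagger HU$ is diagonal.

Let $R_x=2K\ell_n$, where $n$ is the highest level with a centre in $[x\pm2K\ell_n]$, and let $R_x=0$ if there is no such level. By Proposition~\ref{prop:prob} and \eqref{eq:growth},
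\[
\prob(R_x>r)\le\sum_{n\ge1:\ 2K\ell_n>r}5K\ell_n\,\gamma^{c2^{n-1}}\le\gamma^{c\phi(r)},
\]
after decreasing $c$.

Given $O$, $I$ and $r$, let $k$ be the largest integer with $KL_k\le r$, or $k=0$ if there is none. Then $U_kOU_k^\dagger$ and $U_k^\dagger OU_k$ are supported in $I^r$. For $j\ge k$, no block gate of stage $j$ meets $I^{KL_j}$, by the definition of the radii. Replacing $U_j$ by $U_{j+1}$ therefore changes either conjugate of $O$ by at most $C|I|e^{-6\alpha L_j}\|O\|$. Summing over $j\ge k$ and using $r+1\le2KL_k$ proves Theorem~\ref{thm:U}.

\subsection{Upper Bound on the Current}
Changing $H_l$ by an operator that is bounded uniformly in the baths changes the time average of $J$ by $O(1/T)$. Such a change does not affect $\Jne$.

Let $\Sigma\subset\Lambda$ be an interval of $L'\ge20KL_0$ sites, and apply the whole construction to $H_\Sigma$. Let $k$ be the largest integer with $20KL_k\le L'$. Call $\Sigma$ \emph{insulating} if $\Pe_k\cap\Sigma^{L'}=\varnothing$. This event depends only on the variables in $\Sigma$. By Proposition~\ref{prop:prob} and \eqref{eq:growth}, it fails with probability at most $\gamma^{c\phi(L')}$.

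If $\Sigma$ is insulating, no frozen diagram remains after Step 1 of stage $k$. With $U$ the product of the gates so far,
\[
U^\dagger H_\Sigma U=D+V,\qquad\|V\|\le L'e^{-8\alpha L_k}.
\]
The norms of the summands of $D$ add up to at most $C_*L'$. Split $D=D_l+D_r$ according to whether a summand starts to the left of the midpoint of $\Sigma$. The operators $UD_lU^\dagger$ and $UD_rU^\dagger$ commute, and by (L1) neither crosses the midpoint by more than $L'/10$.

Let $V'$ be the sum of $UVU^\dagger$ and of the terms $h_PP$ of $H-H_\Sigma$ that reach at least $L'/10$ sites into $\Sigma$ or extend across it. Every other term of $H_\tot-H_\Sigma$ lies on one definite side and penetrates $\Sigma$ by less than $L'/10$. Add these terms to $UD_lU^\dagger$ or $UD_rU^\dagger$ according to their side. This gives
\[
H_\tot=H_l'+H_r'+V',\qquad[H_l',H_r']=0.
\]
The bath Hamiltonians commute with $V'$. Hence
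\[
\|[H_\tot,H_l']\|=\|[V',H_l']\|\le C_*L'^2e^{-8\alpha L_k}+C_*\sum_{j\ge L'/10}(L'+j)^2(4\gamma)^j\le\gamma^{cL'}.
\]
Since $H_l-H_l'$ acts on the chain only, $|\Jne|\le\gamma^{cL'}$.

Taking $\Sigma=\Lambda$ gives the upper bound of Theorem~\ref{thm:J}. For the expectation, take $\lfloor\sqrt L\rfloor$ disjoint intervals of $\lfloor\sqrt L\rfloor$ sites. By independence, one of them is insulating except with probability $\gamma^{c\sqrt L}$. On the exceptional event we use $\|J\|\le C_*L$.

\subsection{Lower Bound on the Current}
We choose baths that act as two periodic drives. Fix $s>0$ and $\omega=2\pi/s$. On $L^2$ of the circle, take $H_B=-i\omega\partial_\varphi$ and $V_B=\cos\varphi$, both compressed to the Fourier modes $|m|\le M$. By the remark above, we may replace $H_l$ by $H_{B,l}$. The current is then the compression of $\omega\sin(\varphi_1)X_1$.

For fixed $T$ and $M\to\infty$, the evolution in the interaction picture of the baths converges strongly to the one generated by
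\[
H+\cos(\omega t+\varphi_1)X_1+\cos(\omega t+\varphi_2)X_L .
\]
Let $u$ be its evolution over one period. Concentrate the bath state near given $(\varphi_1,\varphi_2)$, start the chain in an eigenvector $\psi$ of $u$, and let $T$ be a multiple of $s$. This shows that
\[
\Jne\ge j_\psi:=\frac\omega s\int_0^s\sin(\omega t+\varphi_1)\langle X_1(t)\rangle_\psi\,dt=\frac\omega s\big\langle-iu^\dagger\partial_{\varphi_1}u\big\rangle_\psi,
\]
where the last equality is Duhamel's formula. Over an eigenbasis, the $j_\psi$ sum to zero because $\tau(X_1)=0$. So the average of $|j_\psi|$ is at most $2\Jne$, and
\begin{equation}\label{eq:floquet}
|\partial_{\varphi_1}\tau(u)|\le s^2\Jne/\pi .
\end{equation}

Expand $\tau(u)$ in a Dyson series. The terms involving at most one of the two drives have a sum independent of $\varphi_1$, by time translation. In terms involving both drives and at most one factor $H$, the trace does not depend on the order of the factors. Their time integrals factorize and vanish. The only remaining contribution of order at most four has one factor from each drive and two factors $H$. With $\zeta=\tau([H,X_1][H,X_L])$, it equals
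\[
\frac{\zeta s}4\int_0^sr(s-r)\cos(\omega r+\varphi_1-\varphi_2)\,dr=-\frac{\zeta s^4}{8\pi^2}\cos(\varphi_1-\varphi_2).
\]
For $sL\le1$, the higher orders contribute at most $C_*(sL)^5$ to the derivative in \eqref{eq:floquet}. Choosing $\varphi_1-\varphi_2=\pi/2$ and $s=c|\zeta|/L^5$, we obtain
\[
\Jne\ge c|\zeta|^3/L^{10}.
\]

Expanding $H$ in strings gives $\zeta=8h_{Z_1Z_L}h_{Y_1Y_L}+\zeta'$, where $\zeta'$ involves neither of these two coefficients. They are independent, and each is uniform on an interval of length $2\gamma^{pL}$. Thus $|h_{Y_1Y_L}|\ge\gamma^{(p+1)L}$ except with probability $\gamma^L$. Given this, $|\zeta|\ge\gamma^{2(p+1)L}$ except with probability $\gamma^L$. On the resulting event,
\[
\Jne\ge c\gamma^{12pL}/L^{10}\ge\gamma^{13pL},
\]
which completes the proof of Theorem~\ref{thm:J}.

\end{document}
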